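\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[normalem]{ulem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\init}{in}

\title{Polynomial-Size Hitting Sets for Narrow Read-once Oblivious Branching Programs via Length Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Forbes and Shpilka reduced explicit Noether Normalization for simultaneous conjugation to hitting sets for read-once oblivious algebraic branching programs (ROABPs). Known explicit hitting sets for this model are quasipolynomial in size. We show that the length of the program is not the source of the difficulty. In characteristic zero, we construct hitting sets of size $d\cdot\poly(n,w)$ for $n$-variate ROABPs of width $w$ and individual degree $d$, in an unknown variable order. They are explicit except for a table of $\poly(w)$ bits, which is independent of $n$ and $d$ and can be computed in time $2^{\poly(w)}$. Black-box identity testing of ROABPs is therefore fixed-parameter tractable in the width, and takes polynomial time for all widths up to a fixed power of $\log n$.

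With no table we obtain size $d\cdot n^{O(\log w)}$. This bound was previously available only when the variable order is known.

Both results hold for the larger class of tree tensor networks of unknown shape, and both hold over every field once $w$ is replaced by $wd$ in the bounds. For width $n^{\Omega(1)}$ the problem remains open.
\end{abstract}

\section{Introduction}

A dimension count often shows that a small object exists without giving any way to write it down. Hitting sets are a central example. A random set of polynomial size detects every non-zero polynomial with a small circuit~\cite{HS80}, while the general deterministic constructions search through a space of exponential size~\cite{Mul17,GSS19}. Mulmuley~\cite{Mul17} showed that making Noether's Normalization Lemma constructive is a problem of this kind.

Forbes and Shpilka~\cite{FS13a} found that for the invariants of matrices under simultaneous conjugation, it suffices to hit read-once oblivious algebraic branching programs (ROABPs). The quasipolynomial loss in their result comes entirely from their hitting set for this model~\cite{FS13b}, and removing that loss has since become one of the main problems in identity testing. The constructions for this model proceed in about $\log n$ rounds, each of which halves the length of the program. The cost of a round grows with the width, and usually also with the length.

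In this paper we confine the search to programs whose length is polynomial in their width. A good list of weight assignments for such short programs, found once, gives polynomial-size hitting sets for programs of every length.

\subsection{Polynomial Identity Testing}

Polynomial identity testing (PIT) is the problem of deciding whether a succinctly described polynomial is zero. A black-box test may only evaluate the polynomial, so a deterministic one amounts to the following object.

\begin{definition}
A set $\cH\subseteq\F^n$ is a \textbf{hitting set} for a class of $n$-variate polynomials if no non-zero member of the class vanishes on all of $\cH$. It is \textbf{$t$-explicit} if each of its points can be computed from its index in time $t$.
\end{definition}

As in~\cite{FS13a}, field operations have unit cost and an enumeration of the field is available. If $\F$ has fewer elements than the claimed size of $\cH$, we take the points in an extension of $\F$.

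\subsection{ROABPs and Tree Rank}

\begin{definition}
An \textbf{ROABP} of width $w$ and individual degree $d$ is an expression
\[u^{\mathsf T}M_1(x_{\pi(1)})\cdots M_n(x_{\pi(n)})\,v\;,\]
where $u,v\in\F^w$, the \textbf{order} $\pi$ is a permutation, and each $M_i$ is a $w\times w$ matrix of univariate polynomials of degree at most $d$.
\end{definition}

A hitting set for \emph{unknown order} must work for all $\pi$ at once. Our arguments use only the ranks of coefficient matrices, as studied by Nisan~\cite{Nis91}, and they apply to trees as well as to paths.

\begin{definition}
For $f\in\F[\vec x]$ and $S\subseteq[n]$, view $f$ as a polynomial in the variables outside $S$, and let $V_S\subseteq\F[\vec x_S]$ be the span of its coefficients. A \textbf{variable tree} is a rooted tree with leaves $1,\ldots,n$ in which each internal node has two children. We identify a node with the set of leaves below it. The polynomial $f$ has \textbf{tree rank} at most $w$ if some variable tree has $\dim V_S\le w$ at every node $S$.
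\end{definition}

These are the tree tensor networks, or hierarchical Tucker tensors~\cite{HK09}. A width-$w$ ROABP in any order has tree rank at most $w^2$, and a read-once formula has tree rank at most $2$ (Lemma~\ref{examples}). The main question about the model is the following.

\begin{question}\label{q:full}
Do ROABPs have $\poly(n,w,d)$-explicit hitting sets of size $\poly(n,w,d)$?
\end{question}

One can separate the roles of the length and the width by asking for less.

\begin{question}\label{q:fpt}
Can a hitting set for ROABPs be constructed in time $g(w)\cdot\poly(n,d)$, for some function $g$ and a polynomial that does not depend on $w$?
\end{question}

\subsection{Earlier results}

For known order, Forbes and Shpilka~\cite{FS13b} achieved size $(ndw)^{O(\log n)}$. Following Forbes, Saptharishi and Shpilka~\cite{FSS14}, the same bound was obtained for unknown order by Agrawal, Gurjar, Korwar and Saxena~\cite{AGKS15}. Two later results improve on this for narrow programs. Both assume that the characteristic is zero or large.
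\begin{itemize}
\item For known order, Gurjar, Korwar and Saxena~\cite{GKS17} achieved size $O(ndw^{\log n})$. This is superpolynomial in $n$ as soon as $w$ is unbounded.
\item For unknown order, Guo and Gurjar~\cite{GG20} achieved size polynomial in
\[d\cdot(nw)^{\log n/\max\{1,\,\log\log n-\log\log w\}}\;.\]
This is the bound still quoted in~\cite{KST26}. For $w\le\poly(\log n)$ it is $\poly(d)\cdot n^{O(\log n/\log\log n)}$.
\end{itemize}
For trees, Minahan and Volkovich~\cite{MV18} gave polynomial-size hitting sets for read-once formulas. Saptharishi and Tengse~\cite{ST18} extended the methods of~\cite{AGKS15,GKS17} to circuits with a unique parse tree, with polynomial size when the width is bounded and the tree is known.

Recently, polynomial-size hitting sets were found for non-commutative branching programs~\cite{OAI26,BLM26}, and for polynomials with few independent partial derivatives~\cite{BLM26}. The former consist of matrices, so they do not give points of $\F^n$ for ROABPs. The latter do not apply, since a width-one ROABP can have exponentially many independent derivatives.

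\subsection{Our Results}

Throughout, $n,w\ge2$ and $d\ge1$. Call the characteristic of $\F$ \emph{large} if it is zero or greater than $d$.

\paragraph{Polynomial size, given a table for the width:} Our main theorem answers Question~\ref{q:fpt}, with no knowledge of the order or of the tree.

\begin{theorem}\label{thm:main}
Let $\F$ have large characteristic. The $n$-variate polynomials of individual degree at most $d$ and tree rank at most $w$ have a hitting set of size $d\cdot\poly(n,w)$. It is $\poly(n,w,d)$-explicit given a table of $\poly(w)$ bits. The table depends only on $w$ and the characteristic, and can be computed deterministically in time $2^{\poly(w)}$.

Over an arbitrary field the same holds with $w$ replaced by $wd$ in the bounds and in the table.
\end{theorem}

\begin{corollary}\label{cor:polytime}
There is a constant $c>0$ such that ROABPs of unknown order and width at most $(\log n)^c$ have a deterministic black-box identity test running in time $\poly(n,d)$, in large characteristic. For bounded $d$ this holds over every field.
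\end{corollary}

To our knowledge this is new even when the order is known.

\paragraph{All widths, with no table:} A fully explicit table gives the next bound.

\begin{theorem}\label{thm:explicit}
The class in Theorem~\ref{thm:main} has a $\poly(n,w,d)$-explicit hitting set of size $d\cdot n^{O(\log w)}$ in large characteristic, and of size $n^{O(\log(wd))}$ over every field.
\end{theorem}

Up to the constant in the exponent, this is the known-order bound of~\cite{GKS17}, now for unknown orders and unknown trees. For example, at polylogarithmic width it lowers the exponent of $n$ from $O(\log n/\log\log n)$ to $O(\log\log n)$.

\paragraph{What remains open:} We do not settle Question~\ref{q:full}. For $w=n^{\Omega(1)}$, Theorem~\ref{thm:explicit} only matches~\cite{AGKS15}. The programs arising in~\cite{FS13a} are of this kind, so we do not improve the separating invariants constructed there. A polynomial-time construction of our table would answer Question~\ref{q:full} in large characteristic.

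\paragraph{The method:} We repeatedly apply the substitution
\[t\mapsto t^R,\qquad x_i\mapsto t^{\omega_i}(1+x_i)\]
with pseudorandom weights $\omega_i$, and follow the limit at $t=0$ of each space $V_S$. A limit that is spanned by monomials and closed under derivatives has few variables and low degree, and later rounds leave it unchanged. We call it \emph{settled}. Once the nodes $\ell$ levels below $S$ have settled, $S$ behaves like a program with $\poly(w,2^\ell)$ variables, and two well-chosen rounds settle it too. When the root settles, the polynomial has been hit.

Three observations make the cost of a round independent of $n$. First, $R$ need only exceed the degree of these local limits, and not the degree of $f$. Second, a round that fails at a node only delays that node, so no union bound over the nodes is needed in any one round. Third, the few variables that matter can be hashed to a small range by reusing the random bits of earlier rounds. With $\ell\approx\log w$, there are $O(1+\log n/\log w)$ rounds, each costing a factor $\poly(w)$.

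Several ingredients come from earlier work. Shifting to obtain monomials of small support is due to Agrawal, Saha and Saxena~\cite{ASS13}, and isolating a basis by weights is due to~\cite{AGKS15}. That a shift by isolating weights gives a basis of small support, and indeed one closed under division, was shown in~\cite{GKST17,FGS18}. Lemma~\ref{closed} is a form of this fact, proved in the manner of the leading-monomial argument of~\cite{FS13a}. Degree growth that depends only on the width appears in~\cite{GKS17}, and shortening the seeds of later rounds by hashing appears in~\cite{GG20}. Our covering by disjoint bad intervals resembles Schulman's analysis of tree codes~\cite{Sch96}.

\subsection{Notation}

Logarithms are in base two. For spaces of polynomials $W,W'$, we write $W\cdot W'$ for the span of all products. If they involve disjoint variables, its dimension is $\dim W\cdot\dim W'$. A space is \emph{monomial} if it is spanned by monomials. The shift $x_i\mapsto1+x_i$ of all variables is denoted by $\tau$.

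Weight vectors $\omega$ have positive integer entries, and $\vec x^{\,a}$ has weight $\langle\omega,a\rangle$. For $g\ne0$, the \emph{initial form} $\init_\omega g$ is the sum of the terms of $g$ of least weight. For a finite-dimensional space $W$, we let $\init_\omega W$ be the span of the initial forms of its non-zero elements. This is the associated graded space of the filtration of $W$ by least weight, so it has dimension $\dim W$. We say that $\omega$ \emph{isolates} $W$ if $\init_\omega W$ is monomial.

We fix
\[r:=w^2,\qquad D:=6\lceil\log n\rceil,\qquad
\Delta:=\begin{cases}r&\text{in large characteristic,}\\ rd&\text{otherwise.}\end{cases}\]

\subsection{Organization}

Section~\ref{sec:tree} collects facts about tree rank. Sections~\ref{sec:limits} and~\ref{sec:hasse} analyze a single round. Section~\ref{sec:reduce} reduces long programs to short ones. Section~\ref{sec:lists} handles the short programs and completes the proofs.

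\section{Properties of Tree Rank}\label{sec:tree}

We start with two standard facts about the spaces $V_S$.

\begin{lemma}\label{basic}
For every $S$, $\dim V_S=\dim V_{[n]\setminus S}$. For disjoint $S$ and $S'$, $V_{S\cup S'}\subseteq V_S\cd V_{S'}$.
\end{lemma}
\begin{proof}
Arrange the coefficients of $f$ in a matrix indexed by the monomials in $S$ and the monomials outside $S$. The two dimensions are its row rank and its column rank. For the second claim, the coefficients of any $g\in V_{S\cup S'}$ with respect to $\vec x_{S'}$ lie in $V_S$. Hence $g\in V_S\otimes\F[\vec x_{S'}]$, and by symmetry $g\in\F[\vec x_S]\otimes V_{S'}$. The intersection of these spaces is $V_S\otimes V_{S'}$.
\end{proof}

\begin{lemma}\label{examples}
A width-$w$ ROABP has tree rank at most $w^2$. A read-once formula has tree rank at most $2$.
\end{lemma}
\begin{proof}
If $S$ is an interval in the order of the ROABP, then $V_S$ lies in the span of the $w^2$ entries of the corresponding product of matrices. So any tree of intervals will do. If a subformula $g$ of a read-once formula has variable set $S$, then $f=ag+b$ with $a,b$ free of $\vec x_S$. So $V_S$ lies in the span of $1$ and $g$.
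\end{proof}

The next lemma balances the tree, in the way Brent~\cite{Bre74} balances a formula.

\begin{lemma}\label{balance}
If $f$ has tree rank at most $w$, then some variable tree of depth at most $D$ has $\dim V_S\le r$ at every node.
\end{lemma}
\begin{proof}
Fix a tree that witnesses the tree rank. A \emph{piece} is a non-empty set $A\setminus A'$, where $A$ is a node and $A'$ is empty or a proper descendant of $A$. The complement of a piece is the disjoint union of $[n]\setminus A$ and $A'$. By Lemma~\ref{basic}, every piece $S$ has $\dim V_S\le w^2$. We show that at most three successive binary splits divide a piece of size $k\ge2$ into pieces of size at most $2k/3$. Starting from $[n]$, this gives depth at most $3\lceil\log_{3/2}n\rceil\le D$.

\uline{$A'$ empty:} Descend from $A$, always to the larger child, until reaching a node $A''$ with $|A''|\le2k/3$. Then $|A''|>k/3$. Split $A$ into $A''$ and $A\setminus A''$.

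\uline{$A'$ non-empty:} Let $A=P_0\supset\cdots\supset P_s=A'$ be the path between the two nodes, and let $j$ be least with $|A\setminus P_j|>k/2$. Split off $A\setminus P_{j-1}$ and then $P_j\setminus A'$, omitting a split if the set is empty. Each has size at most $k/2$. What remains is the node $P_{j-1}\setminus P_j$. Unless it is a leaf, split it as in the first case.
\end{proof}

\section{Limits of Spaces of Polynomials}\label{sec:limits}

\begin{definition}
Let $V\subseteq\F(t)[\vec x]$ be a finite-dimensional $\F(t)$-subspace. Its \textbf{limit} is the $\F$-space
\[\lim V:=\{p(0,\vec x): p\in V\cap\F[t,\vec x]\}\;.\]
\end{definition}

Limits keep the two properties of the spaces $V_S$ that we need.

\begin{lemma}\label{limits}
We have $\dim_\F\lim V=\dim_{\F(t)}V$. If $V\subseteq V'\cdot V''$, where $V'$ and $V''$ involve disjoint variables, then $\lim V\subseteq\lim V'\cdot\lim V''$.
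\end{lemma}
\begin{proof}
The $\F[t]$-module $N=V\cap\F[t,\vec x]$ lies in a free module of finite rank and spans $V$. So it is free of rank $\dim V$. The kernel of evaluation at $t=0$ on $N$ is $tN$, which gives the first claim. For the second, $\lim V'\cdot\lim V''$ is contained in $\lim(V'\cdot V'')$. The two have the same dimension, so they are equal, and the latter contains $\lim V$.
\end{proof}

Fix an integer $R\ge1$. For a weight vector $\omega$, let $\phi_\omega$ be the endomorphism of the $\F$-algebra $\F(t)[\vec x]$ given by
\[t\mapsto t^R,\qquad x_i\mapsto t^{\omega_i}(1+x_i)\;.\]
Write $\phi_\omega V$ for the $\F(t)$-span of the image of $V$. The map $\phi_\omega$ is a field embedding on coefficients followed by an invertible affine change of each variable. So $\dim\phi_\omega V=\dim V$, and no individual degree increases.

We now show that the effect of $\phi_\omega$ can be read off from the limit alone. The hypothesis concerns only the limit, and $V$ itself may have very large degree.

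\begin{lemma}\label{onestep}
Let $W=\lim V$. Suppose that $\init_\omega g$ has weight less than $R$ for every non-zero $g\in W$, or that $V$ has a basis in $\F[\vec x]$. Then $\lim\phi_\omega V=\tau(\init_\omega W)$.
\end{lemma}
\begin{proof}
Let $g\in W$ be non-zero, and let $k$ be the weight of $\init_\omega g$. Choose $p=g+tp'\in V$ with $p'\in\F[t,\vec x]$. Under the second hypothesis we can take $p'=0$. Then
\[\phi_\omega(p)=\phi_\omega(g)+t^R\phi_\omega(p')\equiv t^k\,\tau(\init_\omega g)\pmod{t^{k+1}}\;.\]
Dividing by $t^k$ shows that $\tau(\init_\omega g)\in\lim\phi_\omega V$. Thus $\tau(\init_\omega W)\subseteq\lim\phi_\omega V$, and both spaces have dimension $\dim V$.
\end{proof}

\section{Hasse Derivatives and Settled Spaces}\label{sec:hasse}

The Hasse derivative $\partial_{x_i^e}$ sends $g$ to the coefficient of $y^e$ in $g(x_1,\ldots,x_i+y,\ldots,x_n)$. It commutes with $\tau$, and it sends $x_i^a$ to $\binom ae x_i^{a-e}$.

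\begin{definition}
A finite-dimensional space of polynomials is \textbf{closed} if every $\partial_{x_i^e}$ maps it into itself. It is \textbf{settled} if it is closed and monomial.
\end{definition}

Settled spaces are small in every respect.

\begin{lemma}\label{small}
A settled space $W$ of dimension at most $r$ and individual degree at most $d$ involves at most $r$ variables and has total degree at most $\Delta$. If $\dim W=1$, then $W$ consists of the constants.
\end{lemma}
\begin{proof}
Let $\vec x^{\,a}\in W$. Applying $\partial_{x_j^{a_j}}$ for all $j\ne i$ shows that $x_i^{a_i}\in W$, and applying it for all $j$ shows that $1\in W$. So at most $r$ variables occur, and the degree is at most $rd$. In large characteristic the relevant binomial coefficients are non-zero, so every divisor of $\vec x^{\,a}$ lies in $W$. There are more than $\deg\vec x^{\,a}$ divisors, so the degree is less than $r$.
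\end{proof}

\begin{lemma}\label{closed}
Let $\omega$ be any weight vector.
\begin{enumerate}
\item If $W$ is closed, then $\tau W=W$ and $\init_\omega W$ is closed.
\item If $W$ is monomial, then $\init_\omega(\tau W)$ is closed.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $\partial=\partial_{x_i^e}$ lowers all weights by the same amount. So if $\partial\init_\omega g\ne0$, then it equals $\init_\omega(\partial g)$. Since $\omega_i>0$, it also equals $\init_\omega((1+x_i)^e\partial g)$.

\uline{(1):} By Taylor's formula, $\tau g$ is a sum of iterated Hasse derivatives of $g$. So $\tau W\subseteq W$, and the dimensions agree. The first equality above shows that $\init_\omega W$ is closed.

\uline{(2):} The operator $x_i^e\partial$ multiplies each monomial by a scalar, so it preserves $W$. Hence $(1+x_i)^e\partial$ preserves $\tau W$. Now apply the second equality to $g\in\tau W$.
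\end{proof}

It follows that two isolating steps settle a space, whatever happens between them.

\begin{corollary}\label{twosteps}
Suppose that $W_m=\tau(\init_{\omega_m}W_{m-1})$ for $k\le m\le k'$, where $k<k'$. If $\omega_k$ isolates $W_{k-1}$ and $\omega_{k'}$ isolates $W_{k'-1}$, then $W_{k'}$ is settled.
\end{corollary}
\begin{proof}
The space $W_k$ is the shift of a monomial space, so $\init_{\omega_{k+1}}W_k$ is closed by Lemma~\ref{closed}(2). By part (1) and induction, $W_m=\init_{\omega_m}W_{m-1}$ is closed for $k<m\le k'$. For $m=k'$ it is also monomial.
\end{proof}

\section{Reducing Long Programs to Short Ones}\label{sec:reduce}

Fix an integer $\ell\ge1$, and put $B:=2^\ell$ and $\delta:=1/(512B)$. Let $C=2^b$ be the least power of two with $C\ge r^2B^4/\delta^2$. The next definition describes the short programs. It does not mention $n$.

\begin{definition}
A space of polynomials is \textbf{$0$-simple} if it is spanned by between $1$ and $r$ monomials of degree at most $\Delta$. A space $W$ is \textbf{$(k+1)$-simple} if $\dim W\le r$ and $W\subseteq W'\cdot W''$ for some $k$-simple spaces $W'$ and $W''$.

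A list $\cL=(\lambda_1,\ldots,\lambda_M)$ of vectors in $[\Omega]^C$ is \textbf{isolating} if every $\ell$-simple subspace of $\F[y_1,\ldots,y_C]$ is isolated by all but at most $\delta M$ of its entries.
\end{definition}

Multiplying by the constants shows that a $k$-simple space is $(k+1)$-simple. An $\ell$-simple space has degree at most $B\Delta$.

In each round we color the variables with $C$ colors and assign weights to the colors using an entry of $\cL$. The coloring halves the length of a label repeatedly. The first halving uses old random bits, and the last uses the most recent ones.

\begin{construction}\label{construction}
Let $\cL=(\lambda_1,\ldots,\lambda_M)$ be an isolating list in $[\Omega]^C$. Put $R:=B\Delta\Omega+1$ and $T:=4\lceil D/\ell\rceil$, and let $J\ge0$ be least with $C^{2^J}\ge n$. A \textbf{seed} consists of strings $\sigma_m\in\{0,1\}^b$ for $-2^J<m\le T$ and indices $z_m\in[M]$ for $1\le m\le T$.

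For $m\in[T]$ and $i\in[n]$, define labels $c_{m,j}(i)\in\{0,1\}^{b2^j}$ for $j=J,\ldots,0$. The label $c_{m,J}(i)$ is the binary expansion of $i-1$. For $j<J$, let $s_{m,j}$ be the concatenation of the $\sigma_k$ with $m-2^{j+1}<k\le m-2^j$. If $\alpha$ and $\beta$ are the two halves of $c_{m,j+1}(i)$, set
\[c_{m,j}(i):=\alpha+s_{m,j}\beta\;,\]
computed in the field with $C^{2^j}$ elements. Identify $\{0,1\}^b$ with $[C]$, and let $\omega_{m,i}$ be coordinate $c_{m,0}(i)$ of $\lambda_{z_m}$. Let $\omega_{-1}$ and $\omega_0$ be all-ones vectors. Define $G=(G_1,\ldots,G_n)$ by
\[G_i(t):=\sum_{m=-1}^{T}t^{e_{m,i}},\qquad e_{m,i}:=\sum_{k=-1}^{m}R^{T-k}\omega_{k,i}\;.\]
Fix a set $\Theta\subseteq\F$ of size $ndR^{T+2}+1$. Let $\cH$ consist of the points $G(\theta)$, over all seeds and all $\theta\in\Theta$.
\end{construction}

Note that $G_i$ is obtained from $x_i$ by applying $\phi_{\omega_{-1}},\phi_{\omega_0},\ldots,\phi_{\omega_T}$ in turn and then setting $x_i=0$.

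For the analysis, fix $f\ne0$ of individual degree at most $d$ and tree rank at most $w$, together with the tree from Lemma~\ref{balance}. For a node $S$, let $V_{S,-2}$ be the $\F(t)$-span of $V_S$, and put
\[V_{S,m}:=\phi_{\omega_m}V_{S,m-1},\qquad W_{S,m}:=\lim V_{S,m}\;.\]
By Lemmas~\ref{basic} and~\ref{limits}, for every $m$ and every node $S$ with children $S',S''$,
\begin{equation}\label{eq:nested}
1\le\dim W_{S,m}\le r,\qquad W_{S,m}\subseteq W_{S',m}\cdot W_{S'',m}\;.
\end{equation}
The dimension bound holds at the leaves too, and all these spaces have individual degree at most $d$.

Call a node \emph{major} if it is a leaf or its depth is divisible by $\ell$. The \emph{successors} of an internal major node are its nearest major descendants, and there are at most $B$ of them. A path from the root contains at most $\lceil D/\ell\rceil=T/4$ internal major nodes.

\begin{definition}
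Leaves are \textbf{finished} from the outset. An internal major node $S$ is \textbf{active} in round $m\ge1$ if all its successors were finished before that round and $S$ was not. An active node \textbf{succeeds} in round $m$ if $\omega_m$ isolates $W_{S,m-1}$, and otherwise it \textbf{fails}. It becomes finished at the end of the round of its second success.
\end{definition}

The first lemma holds for every seed.

\begin{lemma}\label{deterministic}
If $S$ is finished at the end of round $m\ge0$, then $W_{S,m}$ is settled and does not change in later rounds. If $S$ is active in round $m$, then $W_{S,m-1}$ is $\ell$-simple. If the root is finished at the end of round $T$, then $f(G(t))\ne0$.
\end{lemma}
\begin{proof}
\uline{Settled spaces persist:} A settled $W_{S,m}$ has degree at most $\Delta$ by Lemma~\ref{small}, and $\Delta\Omega<R$. Lemmas~\ref{onestep} and~\ref{closed} give $W_{S,m+1}=\tau(\init_{\omega_{m+1}}W_{S,m})=W_{S,m}$.

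\uline{Leaves:} Every weight vector isolates a univariate space. Since $V_{S,-2}$ has a basis in $\F[\vec x]$, Lemma~\ref{onestep} shows that $W_{S,-1}$ is the shift of a monomial space. By Lemma~\ref{closed}, $\init_{\omega_0}W_{S,-1}$ is settled, so its degree is at most $\Delta<R$. Lemma~\ref{onestep} therefore applies again, and $W_{S,0}$ is this settled space.

\uline{Internal nodes:} We induct on $m$. If $S$ is active in round $m$, the spaces of its successors are settled, and hence $0$-simple. They lie at most $\ell$ levels below $S$, so~\eqref{eq:nested} shows that $W_{S,m-1}$ is $\ell$-simple. Its monomials have weight at most $B\Delta\Omega<R$. Thus $W_{S,m}=\tau(\init_{\omega_m}W_{S,m-1})$ by Lemma~\ref{onestep}. A node stays active until it finishes, so Corollary~\ref{twosteps} shows that it is settled at that point.

\uline{The root:} The space $V_{[n],T}$ is spanned by $F:=\phi_{\omega_T}\cdots\phi_{\omega_{-1}}(f)$. If its limit is settled, then by Lemma~\ref{small} some $\F(t)$-multiple $p$ of $F$ lies in $\F[t,\vec x]$ and has $p(0,\vec x)=1$. Hence $p(t,\vec0)\ne0$, and so $f(G(t))=F(t,\vec0)\ne0$.
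\end{proof}

Now choose the seed uniformly at random. By the \emph{history up to $m$} we mean all $\sigma_k$ and $z_k$ with $k\le m$. It determines the first $m$ rounds. We attribute each failure to an event that is very unlikely if it involves a long stretch of the history.

\begin{lemma}\label{events}
For each internal major node $S$, each $m\in[T]$ and each $\kappa\in\{1,2,4,\ldots,2^J\}$, there is an event $\cE(S,m,\kappa)$ with the following properties.
\begin{enumerate}
\item It is determined by the history up to $m$.
\item Its probability, given any history up to $m-\kappa$, is at most $\delta^\kappa$.
\item If $S$ fails in round $m$, then $\cE(S,m,\kappa)$ occurs for some $\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a finished node $U$, let $X_U$ be the set of variables in its settled space. Then $|X_U|\le r$. For a leaf, $X_U$ does not depend on the seed. For an internal node, \eqref{eq:nested} shows that $X_U$ is contained in the union of the sets of its successors. When $S$ is active, let $X$ be the union of the sets of the successors of $S$. The spaces witnessing that $W_{S,m-1}$ is $\ell$-simple involve only variables in $X$.

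\uline{$\kappa=1$:} Let $\cE(S,m,1)$ be the event that $S$ is active in round $m$, that $c_{m,0}$ is injective on $X$, and that $S$ fails. The history up to $m-1$ determines the first two conditions, the coloring and the space $W_{S,m-1}$. When the two conditions hold, renaming each variable of $X$ by its color turns $W_{S,m-1}$ into an $\ell$-simple subspace of $\F[y_1,\ldots,y_C]$. The index $z_m$ is independent of that history and $\cL$ is isolating, so the conditional probability is at most $\delta$.

\uline{$\kappa=2^{j+1}$:} Consider the major nodes reached from $S$ by $2^j+1$ successor steps, together with the leaves reached by fewer steps. There are at most $B^{2^j+1}$ such nodes $U$. Let $Y$ be the union of $X_U$ over those that are leaves or were finished by the end of round $m-\kappa$. Let $\cE(S,m,\kappa)$ be the event that two variables in $Y$ have different labels under $c_{m,j+1}$ and the same label under $c_{m,j}$.

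The history up to $m-\kappa$ determines $Y$ and $c_{m,j+1}$, and is independent of $s_{m,j}$. Two different labels collide for at most one value of $s_{m,j}$. So the conditional probability is at most
\[|Y|^2\,C^{-2^j}\le r^2B^{2^{j+1}+2}\,C^{-2^j}\le\left(r^2B^4/C\right)^{2^j}\le\delta^\kappa\;.\]

\uline{Every failure is covered:} Suppose that $S$ fails in round $m$ and $\cE(S,m,1)$ does not occur. Then $c_{m,0}$ is not injective on $X$. Since $c_{m,J}$ is injective, there is a $j$ for which two variables of $X$ differ under $c_{m,j+1}$ and agree under $c_{m,j}$. The successors of $S$ were finished by the end of round $m-1$, and a node finishes at least two rounds after each of its internal successors. So every internal node $U$ considered above was finished by the end of round $m-1-2^{j+1}$. It follows that $X\subseteq Y$, and $\cE(S,m,2^{j+1})$ occurs.
\end{proof}

A long delay at the root forces many failures along a single path, and this is unlikely.

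\begin{lemma}\label{rootfinishes}
With positive probability, the root is finished at the end of round $T$.
\end{lemma}
\begin{proof}
Suppose it is not. Let $S_T$ be a lowest major node that is unfinished before round $T$. It is active in round $T$. Given $S_m$ active in round $m\ge2$, either $S_m$ is active in round $m-1$, or one of its successors finishes in round $m-1$ and so is active then. Let $S_{m-1}$ be such a node. We obtain nodes $S_1,\ldots,S_T$ on one path, with $S_m$ active in round $m$. The path has at most $T/4$ internal major nodes, and each succeeds at most twice. Hence $S_m$ fails in round $m$ for at least $T/2$ values of $m$.

For each such $m$, choose $\kappa_m$ such that $\cE(S_m,m,\kappa_m)$ occurs. Select the last failing round $m$, discard all failing rounds in $(m-\kappa_m,m]$, and repeat. The selected intervals are disjoint and cover all the failing rounds. So their total length $\Lambda$ is at least $T/2$.

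We now take a union bound. The sequence $S_1,\ldots,S_T$ is determined by $S_1$ and by the rounds in which it moves up, so there are at most $n2^T$ sequences. Fix a sequence and a family of disjoint intervals. Conditioning from left to right and using Lemma~\ref{events}, all the corresponding events occur with probability at most $\delta^\Lambda\le\delta^{T/4}\delta^{\Lambda/2}$. Each $m\in[T]$ is the right end of at most one interval, so the sum of $\delta^{\Lambda/2}$ over all families is at most
\[\Big(1+\sum_{\kappa\ge1}\delta^{\kappa/2}\Big)^T\le2^T\;.\]
Finally $n\le2^D\le B^{T/4}$. The total probability is at most $(256B\delta)^{T/4}=2^{-T/4}<1$.
\end{proof}

This gives the reduction.

\begin{theorem}\label{thm:reduction}
The set $\cH$ of Construction~\ref{construction} is a hitting set for the $n$-variate polynomials of individual degree at most $d$ and tree rank at most $w$. Its size is at most $2n^3d\,(CMR)^{T+2}$. Given $\cL$, it is $\poly(n,C,M,\log(Rd))$-explicit.
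\end{theorem}
\begin{proof}
\uline{Hitting:} By Lemmas~\ref{deterministic} and~\ref{rootfinishes}, some seed has $f(G(t))\ne0$. Since $\Omega<R$, each $G_i$ has degree at most $R^{T+2}$. So $f(G(t))$ has degree less than $|\Theta|$, and it is non-zero at some $\theta\in\Theta$.

\uline{Size:} The minimality of $J$ gives $C^{2^J}\le\max(C,n^2)$. So there are at most $n^2C^{T+1}M^T$ seeds, and each contributes at most $|\Theta|$ points.

\uline{Explicitness:} The finite fields used for the labels have fewer than $n$ elements, so they can be built by search. The exponents $e_{m,i}$ have $O(T\log R)$ bits, and $G(\theta)$ is computed by repeated squaring.
\end{proof}

\section{Isolating Lists and the Hitting Sets}\label{sec:lists}

It remains to supply the list. For $\ell=1$ the weights of Klivans and Spielman~\cite{KS01} are enough.

\begin{lemma}\label{ks}
For $\ell=1$, an isolating list with $M,\Omega\le\poly(r,\Delta)$ can be computed in time $\poly(r,\Delta)$.
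\end{lemma}
\begin{proof}
Let $q$ be the least prime greater than $2\Delta$ and $r^4C/\delta$, and put $M=\Omega=q$. For $z\in[q]$, let coordinate $c$ of $\lambda_z$ be the element of $[q]$ congruent to $z^c$ modulo $q$. A $1$-simple space lies in the span of at most $r^2$ monomials of degree at most $2\Delta$. It is isolated whenever these monomials receive distinct weights. If distinct exponent vectors $a,a'$ receive the same weight, then $z$ is a root modulo $q$ of $\sum_c(a_c-a'_c)z^c$. This polynomial is non-zero modulo $q$ and has degree at most $C$. So at most $r^4C\le\delta q$ values of $z$ are bad.
\end{proof}

For larger $\ell$ we sample the list and then search for it. Let $W\subseteq\F[y_1,\ldots,y_C]$ have dimension $k$, and form the matrix whose rows are the coefficient vectors of a basis of $W$. A \emph{base} of $W$ is a set of $k$ monomials whose columns have non-zero determinant. Let $\Sigma(W)\subseteq\N^C$ consist of the sums of the exponent vectors of the bases. Call $\lambda$ \emph{good} for a finite set $\Sigma$ if exactly one $a\in\Sigma$ minimizes $\langle\lambda,a\rangle$. The second part of the next lemma is the isolation lemma of Mulmuley, Vazirani and Vazirani~\cite{MVV87}, in the form given in~\cite{KS01}.

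\begin{lemma}\label{isolation}
If $\lambda$ is good for $\Sigma(W)$, then it isolates $W$. If $\Sigma\subseteq\{0,\ldots,K\}^C$ is non-empty, then a uniform $\lambda\in[\Omega]^C$ is good for $\Sigma$ with probability at least $1-CK/\Omega$.
\end{lemma}
\begin{proof}
\uline{Good weights isolate:} Choose a basis $g_1,\ldots,g_k$ of $W$ whose initial forms are in reduced echelon form, with pivot monomials $\vec y^{\,a_1},\ldots,\vec y^{\,a_k}$. This can be done separately in each weight. Every monomial of $g_j$ has weight at least $\langle\lambda,a_j\rangle$. Expanding determinants, we see that every base has total weight at least $\mu:=\sum_j\langle\lambda,a_j\rangle$. Moreover, on a set of $k$ monomials of total weight $\mu$, the determinant equals that of the initial forms. So the pivots form a base of least weight. If some $\init_\lambda g_j$ contained a second monomial, exchanging it for $\vec y^{\,a_j}$ would give another base of weight $\mu$, with a different exponent sum. Hence every $\init_\lambda g_j$ is a monomial.

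\uline{Random weights are good:} Fix all coordinates of $\lambda$ except coordinate $c$. As a function of that coordinate, $\min_{a\in\Sigma}\langle\lambda,a\rangle$ is concave and piecewise linear, with integer slopes between $0$ and $K$. So it has at most $K$ corners. If two minimizers differ in coordinate $c$, then that coordinate of $\lambda$ is at a corner. Now take a union bound over $c$.
\end{proof}

We will count and enumerate the possible sets $\Sigma(W)$ using two known results. Both hold over any field.

\begin{theorem}[R\'onyai, Babai and Ganapathy~\cite{RBG01}]\label{rbg}
Let $h_1,\ldots,h_s$ be polynomials of degree at most $e$ in $P$ variables. As the point $\xi$ varies, the \textbf{zero pattern} $\{j:h_j(\xi)=0\}$ takes at most $\binom{se+P}{P}$ values.
\end{theorem}

\begin{theorem}[Koll\'ar~\cite{Kol88}]\label{kollar}
Let $h_1,\ldots,h_s$ be polynomials of degree at most $e$ in $P$ variables, where $e\ge3$ and $P\ge2$. They have no common zero over the algebraic closure if and only if $1=\sum_ju_jh_j$ for some polynomials $u_j$ of degree at most $e^P$.
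\end{theorem}

\begin{lemma}\label{table}
Put $Q:=rB\Delta$. There is an isolating list with $M,\Omega\le\poly(Q)$. It depends only on $r$, $\Delta$, $\ell$ and the characteristic, and can be computed deterministically in time $2^{\poly(Q)}$.
\end{lemma}
\begin{proof}
Note that $C$ and $1/\delta$ are at most $\poly(Q)$.

\uline{Parametrizing the simple spaces:} Take a complete binary tree with $B$ leaves. At each leaf place $r$ monomials of degree at most $\Delta$, allowing repetitions. There are at most $(\Delta+1)^{CrB}$ ways to do this. At each internal node place $r$ linear combinations of the $r^2$ products of the polynomials at its two children. The coefficients of these combinations are $P=(B-1)r^3$ parameters. By induction on the height, every $\ell$-simple space is the span of the $r$ polynomials at the root, for some choice of the monomials and parameters. Let $\mathfrak S$ be the collection of the sets $\Sigma(W)$, where $W$ ranges over these spans and the parameters range over the algebraic closure of $\F$. Each member of $\mathfrak S$ is a non-empty subset of $\{0,\ldots,Q\}^C$.

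\uline{Counting:} Fix the monomials at the leaves. The coefficient matrix of the root polynomials has $r$ rows and at most $r^B$ columns. Its entries are integer polynomials of degree less than $B$ in the parameters. It has $s\le(2r^B)^r$ minors, each of degree at most $rB$. Their zero pattern determines $\dim W$ and the bases of $W$, and hence $\Sigma(W)$. By Theorem~\ref{rbg} there are at most $(srB+1)^P$ patterns. Therefore $|\mathfrak S|\le2^{\poly(Q)}$.

\uline{Existence:} Put $\Omega:=\lceil2CQ/\delta\rceil$ and $M:=\lceil2\delta^{-2}\ln(2|\mathfrak S|)\rceil$, and choose $M$ independent uniform vectors in $[\Omega]^C$. Fix $\Sigma\in\mathfrak S$. By Lemma~\ref{isolation}, each vector fails to be good for $\Sigma$ with probability at most $\delta/2$. By Hoeffding's inequality, more than $\delta M$ of them fail with probability at most $\exp(-M\delta^2/2)\le1/(2|\mathfrak S|)$. So there is a list in which, for every $\Sigma\in\mathfrak S$, all but at most $\delta M$ entries are good. By Lemma~\ref{isolation}, such a list is isolating.

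\uline{Search:} For each choice of leaf monomials, process the minors one at a time, keeping all zero patterns of the minors seen so far. By Theorem~\ref{rbg} there are never more than $2^{\poly(Q)}$ of them. To test whether a proposed pattern occurs, take the minors that should vanish, together with the polynomial $1-u\prod h$. Here $u$ is a new variable and the product is over the minors that should not vanish. These polynomials have degree $2^{\poly(Q)}$ in $P+1$ variables. By Theorem~\ref{kollar}, the existence of a common zero is decided by a linear system of size $2^{\poly(Q)}$ over the prime field. This computes $\mathfrak S$. We then test all $\Omega^{CM}=2^{\poly(Q)}$ lists against $\mathfrak S$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\ell:=\lceil\log(r\Delta)\rceil$, so that $r\Delta\le B\le2r\Delta$, and let the table be the list of Lemma~\ref{table}. Then $C$, $M$ and $R$ are all at most $B^{O(1)}$. Also $B^T\le B^4\,2^{4D}=B^4\,n^{O(1)}$. By Theorem~\ref{thm:reduction}, the hitting set has size $d\cdot\poly(n,B)$ and is $\poly(n,B,\log d)$-explicit. The table has $\poly(B)$ bits and takes time $2^{\poly(B)}$ to compute. Finally, $B\le2w^4$ in large characteristic, and $B\le2w^4d$ in general.
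\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polytime}]
By Lemma~\ref{examples} the tree rank is at most $(\log n)^{2c}$. For small enough $c$, the table of Theorem~\ref{thm:main} is computed in time $\poly(n)$. We then evaluate the polynomial at the $\poly(n,d)$ points of the hitting set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Take $\ell=1$ and the list of Lemma~\ref{ks}. Then $C$, $M$ and $R$ are at most $\poly(r,\Delta)$, and $T=O(\log n)$. Theorem~\ref{thm:reduction} gives size $d\cdot(r\Delta)^{O(\log n)}=d\cdot n^{O(\log(r\Delta))}$. Substituting the two values of $\Delta$ gives the two bounds.
\end{proof}

\end{document}
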